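\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{expl}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\sgn}{sgn}

\title[Minimal grand potentials of the Gross--Neveu model]
{Minimal grand potentials of the massive Gross--Neveu model}
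\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We minimize the renormalized grand potential of the Gross--Neveu model with infinitely many
flavours over all static, statistically translation invariant potentials of finite mean square.
For every bare mass, chemical potential and temperature, the minimizer is unique up to
symmetries, and it is either a constant or the elliptic crystal conjectured by Schnetz, Thies
and Urlichs. The proof expresses the fermion determinant through a Lyapunov exponent, passes
to a dual obstacle problem, and counts spectral gaps by the rank of a Loewner matrix. With $r$
different positive chemical potentials, minimizers have at most $2r+1$ gaps. This bound is
attained, and for $r\geq2$ there may be no periodic minimizer.
\end{abstract}

\maketitle

\section*{Introduction}
\noindent Fermions on a line can lower their energy by forcing the medium that carries them to
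become periodic. The reference model for this effect in field theory is that of Gross and
Neveu~\cite{GN} in the limit of many flavours, which also serves as a continuum model of
conducting polymers~\cite{T06}. Its equilibrium states extremize a product of functional
determinants of the Dirac operator
\[
 H_S=\begin{pmatrix} i\,\d/\d x & -iS\\ iS & -i\,\d/\d x\end{pmatrix}
\]
with respect to the real potential $S(x)$. Let $z=E+i\eta$ lie in the upper half-plane $\C_+$. In
the manner of Gelfand and Yaglom, the determinant of $H_S-z$ on $[0,L]$, with boundary conditions
$y_2(0)=y_1(L)=0$, is represented by the terminal value $y_1(L)$ of
\begin{equation}\label{system}
 y_1'=-izy_1+Sy_2,\qquad y_2'=Sy_1+izy_2,\qquad y(0)=(1,0).
\end{equation}

We do not want to presuppose periodicity. We therefore call $S$ \emph{admissible} if it is a
random element of $L^2_{\rm loc}(\R;\R)$ whose law is translation invariant and
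$\av{S^2}<\infty$, where $\av{X}=\EE\int_0^1X\,\d x$. A periodic $L^2_{\rm loc}$ function, of any
period, is regarded as admissible by translating it uniformly at random. The logarithm of the
determinant per unit length is the Lyapunov exponent
\[
 \ell(z)=\lim_{L\to\infty}L^{-1}\,\EE\log|y_1(L)|.
\]
At temperature $T$ and chemical potential $\mu$, with $\omega_k=(2k+1)\pi T$, the renormalized
grand potential is
\begin{equation}\label{Omega}
 \Omega(S)=\lim_{\Lambda\to\infty}\Big\{\frac{\gamma+\log2\Lambda}{2\pi}\av{S^2}
 -\frac{\gamma}{\pi}\av{S}-2T\!\!\sum_{0<\omega_k<\Lambda}\!\!
 \big[\ell(\mu+i\omega_k)-\omega_k\big]\Big\}.
\end{equation}
For $T=0$ one replaces $2T\sum$ by $\pi^{-1}\int_0^\Lambda\d\omega$. The parameter $\gamma\geq0$
measures the bare fermion mass, the physical mass in the vacuum is $1$, and the grand potential
of the free massless gas has been subtracted. The phase diagram of the model is determined by the
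problem
\begin{equation}\label{prob}
 \Omega(S)\to\min,\qquad S\ \text{admissible}.
\end{equation}
This is the static Hartree--Fock problem of~\cite{STU06,T06}. Its derivation from the theory with
finitely many flavours is not discussed here.

Problem~\eqref{prob} was first studied among constants~\cite{Wolff,Barducci}. Thies and
Urlichs~\cite{TU} found that periodic potentials do better at high density. Schnetz, Thies and
Urlichs then produced the phase diagram now in use, for $\gamma=0$ in~\cite{STU04} and for
$\gamma>0$ in~\cite{STU06}. They conjectured that the potential belongs to a three-parameter
family of elliptic functions, minimized within that family, and checked that the result is a
critical point of $\Omega$. That potentials with more spectral bands are never needed is
expected on physical grounds in~\cite[Section 2]{STU06}. Later support comes from lattice
computations~\cite{FW,Nara}, from stability analysis~\cite{T24} and, for $\gamma=T=0$, from the
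Bethe ansatz~\cite{BMRS}. We know of no published proof of global minimality.

The closest mathematical results concern other functionals. One-gap solutions of the
Peierls--Fr\"ohlich problem were found in~\cite{Belo,BGK}. Krichever and Dzyaloshinskii studied
the ground states of an integrable chain and the stability of its multi-band
extremals~\cite{Kri,DK}. Kennedy and Lieb proved dimerization at half filling~\cite{KL}, and
Frank, Gontier and Lewin showed that Lam\'e potentials saturate a periodic Lieb--Thirring
inequality~\cite{FGL}.

Our first result confirms the conjecture in the whole range of parameters.

\begin{thmx}[Minimal potential]\label{thmA}
Let $\gamma,\mu,T\geq0$. Problem~\eqref{prob} has a solution $S_*$ which is either a non-negative
constant or the periodic function
\begin{equation}\label{crystal}
 S_*(x)=\frac{ab}{c}+\frac{c^2-b^2}{c}\,\sn\xi\,\sn(\xi+\beta),\qquad \xi=x\sqrt{c^2-a^2}.
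\end{equation}
Here $0\leq a<b<c$, with $a>0$ exactly when $\gamma>0$. The elliptic modulus $\kappa$ and the
shift $\beta\in(0,K(\kappa)]$ are given by $\kappa^2=(c^2-b^2)/(c^2-a^2)$ and $\cn\beta=a/c$.
Every solution of~\eqref{prob} is almost surely a translate of $S_*$ if $\gamma>0$, and of
$\pm S_*$ if $\gamma=0$.
\end{thmx}

\noindent Formula~\eqref{crystal} is the ansatz~\cite[Eq.~(5)]{STU06}, written in terms of the
band edges $\pm a,\pm b,\pm c$. Two explicit inequalities, given in
Proposition~\ref{criterion}, decide which alternative occurs. The first order transitions
predicted by constant potentials are absent, and at zero temperature the crystal appears exactly
when $\mu$ exceeds the known baryon mass (see~\cite{T06}).

\begin{thmx}[Phase transitions]\label{thmB}
For each $\gamma\geq0$ the minimum of $\Omega$ is a $C^1$ function of $(\mu,T)$ on $T>0$. It is
$C^1$ in all three parameters on $\gamma,T>0$, and $\av{S_*^2}$ is continuous for all
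$\gamma,\mu,T\geq0$. For $T=0$ one has $S_*\equiv1$ if $\mu\leq\mu_c$, while $S_*$ is not constant
if $\mu>\mu_c$. Here $\mu_c=2/\pi$ for $\gamma=0$, and otherwise
\[
 \mu_c=\frac2\pi\big(\sin\theta+\gamma\artanh(\sin\theta)\big),\qquad
 \theta+\gamma\tan\theta=\frac\pi2,\quad 0<\theta<\frac\pi2.
\]
\end{thmx}

\noindent Since no ansatz enters the proof, we can also let the chemical potential depend on the
flavour. If a fraction $\nu_j>0$ of the flavours has chemical potential $\mu_j$, for finitely many
$j$, then $\Omega$ is the corresponding convex combination of the functionals~\eqref{Omega}. At
any temperature, each Fermi level opens at most one pair of gaps.

\begin{thmx}[Several chemical potentials]\label{thmC}
Let $\gamma,T\geq0$, and let $r$ be the number of distinct non-zero values of $|\mu_j|$.
Problem~\eqref{prob} has a solution. There is a union $\Gamma$ of at most $2r+1$ bounded open
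intervals such that every solution is almost surely a finite-gap potential with spectrum
$\R\setminus\Gamma$. If $r\leq1$, the solution is unique up to translation and sign, and is
constant or of the form~\eqref{crystal}.

For $T=0$, $\gamma>0$ and any $r\geq1$, there are chemical potentials for which $\Gamma$ has
exactly $2r+1$ components. If $r\geq2$, they can be chosen so that no periodic potential
solves~\eqref{prob}.
\end{thmx}

\noindent The case $r=1$ includes the model with charged and neutral flavours of~\cite{BMRS}.

A related problem was solved by Aldana, Caillau and Freitas~\cite{ACF}. To maximize a Dirichlet
determinant over an $L^q$ ball, they regard the potential as the control in the Gelfand--Yaglom
equation. The product of state and costate then obeys a closed differential equation, which for
$q=2$ yields an elliptic function. An analogous closed system arises from~\eqref{system}. In our problem,
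however, the first order condition is the gap equation, which has many solutions, and a
sufficient condition is required. We obtain it from an obstacle problem in the energy variable.
The decisive step is Proposition~\ref{count}, which bounds the number of intervals on which the
solution of that problem is positive.

Several other ingredients are borrowed. Trace formulae were used to express the Gross--Neveu
energy through spectral data in~\cite{DHN}. The identities in Proposition~\ref{identities} are
Dirac versions of those of Johnson and Moser~\cite{JM} and Kotani~\cite{Kot}, and the periodic
case of the sum rule in Proposition~\ref{boundary} is well known (see~\cite{KK}).
Section~\ref{s2} adapts classical finite-gap theory~\cite{Craig,GH}. Bands and gaps are also
selected by a variational inequality in the theory of Lax and Levermore~\cite{LL}.

Section~\ref{s1} shows that $\Omega$ is well defined and linear in $\ell$ and $\av S$.
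Section~\ref{s2} characterizes finite-gap potentials by their Lyapunov exponent. In
Section~\ref{s3} we solve~\eqref{prob} and prove Theorem~\ref{thmA}. Theorems~\ref{thmB}
and~\ref{thmC} are proved in Section~\ref{s4}.

\section{The grand potential of one-dimensional Dirac operators}\label{s1}
\noindent We write
\[
 P[\rho](E+i\eta)=\frac1\pi\int\frac{\eta\,\d\rho(t)}{(E-t)^2+\eta^2}
\]
for the Poisson integral of a measure or a function. A \emph{Pick function} is a holomorphic
function on $\C_+$ with positive imaginary part. If the boundary measure of its imaginary part
vanishes on an open interval, it continues analytically through that interval, and is real with
positive derivative there~\cite{Don}.

Let $S$ be admissible. For solutions of the differential equation in~\eqref{system}, the quotients
$m=y_2/y_1$ and $n=y_1/y_2$ satisfy
\begin{equation}\label{riccati}
 m'=S(1-m^2)+2izm,\qquad n'=S(1-n^2)-2izn.
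\end{equation}
Since $(|y_1|^2-|y_2|^2)'=2\eta|y|^2$, the first flow sends the closed unit disc into the open
disc as $x$ increases, and the second does so as $x$ decreases. The nested images are Weyl's
discs. They shrink to points, because Dirac operators with locally integrable potentials are in
the limit point case at $\pm\infty$~\cite{Wei}. Each equation in~\eqref{riccati} thus has exactly
one solution that stays in the unit disc for all $x\in\R$. From now on $m(x,z)$ and $n(x,z)$ denote
these solutions. They are holomorphic in $z$, and are conjugated when $z$ is replaced by
$-\bar z$. Moreover,
\begin{equation}\label{duhamel}
 m(x,i\eta)=\int_0^\infty e^{-2\eta t}\,\big[S(1-m^2)\big](x-t)\,\d t,
\end{equation}
so almost surely $m(x,i\eta)\to0$ as $\eta\to\infty$. The same holds for $n$.

The analogues of the product of state and costate are
\[
 f_0=\frac{1+mn}{1-mn},\qquad f_1=-i\,\frac{m-n}{1-mn},\qquad f_2=\frac{m+n}{1-mn}.
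\]
By~\eqref{riccati} they satisfy $f_0^2-f_1^2-f_2^2=1$ and
\begin{equation}\label{fsystem}
 f_0'=2Sf_2,\qquad f_1'=2zf_2,\qquad f_2'=2Sf_0-2zf_1.
\end{equation}
The four functions $f_0\pm f_1$ and $f_0\pm f_2$ have positive real part. Indeed, their reciprocals
are
\begin{equation}\label{recip}
 \frac12\Big(\frac{1-\zeta_1}{1+\zeta_1}+\frac{1-\zeta_2}{1+\zeta_2}\Big),\qquad
 (\zeta_1,\zeta_2)=\pm(-im,in),\ \pm(m,n).
\end{equation}
In particular $\Re f_0>0$.

\begin{lemma}\label{zero}
Let $X$ be a real, stationary, locally absolutely continuous process with $X'=X_1+X_2$, where
$\av{|X_1|}<\infty$ and $X_2\geq0$. Then $\av{X_2}=-\av{X_1}$.
\end{lemma}
\begin{proof}
Let $\chi_k(t)=k\arctan(t/k)$. By stationarity $\av{\chi_k'(X)(X_1+X_2)}=0$. Since
$\chi_k'\uparrow1$, we conclude by dominated and monotone convergence.
\end{proof}

\begin{prop}\label{identities}
The Lyapunov exponent exists and equals $\Re w$, where $w(z)=-iz+\av{Sm}$. Furthermore,
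\begin{gather}
 \frac{\ell}{\eta}=\av{\frac{1+|m|^2}{1-|m|^2}}=\av{\frac{1+|n|^2}{1-|n|^2}},\label{id1}\\
 \frac{\d w}{\d z}=-i\av{f_0},\qquad \partial_\eta\ell=\av{\Re f_0}>0,\label{id2}\\
 \frac{\ell}{\eta}-\partial_\eta\ell=\sum_{k\geq1}\av{|m^k-\bar n^k|^2}.\label{id3}
\end{gather}
\end{prop}
\begin{proof}
Let $m_t$ be the solution of the first equation in~\eqref{riccati} that vanishes at $x=t$. Then
$y_1(L)=\exp\int_0^L(-iz+Sm_0)\,\d x$. By stationarity,
$\EE\int_t^{t+1}Sm_0=\EE\int_0^1Sm_{-t}$, and this tends to $\av{Sm}$ as $t\to\infty$. Hence
$\ell=\Re w$.

From~\eqref{riccati} we get
\begin{gather*}
 \big(\log(1-|m|^2)\big)'=-2S\Re m+\frac{4\eta|m|^2}{1-|m|^2},\\
 \big(\log(1-|n|^2)\big)'=-2S\Re n-\frac{4\eta|n|^2}{1-|n|^2},
\end{gather*}
and $(\log(1-mn))'=-S(m+n)$. Lemma~\ref{zero} gives $\av{Sn}=-\av{Sm}$ and then~\eqref{id1}. In
particular $\av{|f_0|}<\infty$, because $2|1-mn|^{-1}\leq(1-|m|^2)^{-1}+(1-|n|^2)^{-1}$.

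The function $\dot m=\partial_zm$ is bounded in $x$ by Cauchy's estimate. Together with the costate
$p=n/(1-mn)$ it satisfies
\[
 \dot m'=2im+2(iz-Sm)\dot m,\qquad p'=S-2(iz-Sm)p.
\]
Thus $(p\dot m)'=S\dot m+i(f_0-1)$, and Lemma~\ref{zero} yields~\eqref{id2}. Finally,
\eqref{id1} and~\eqref{id2} show that the left-hand side of~\eqref{id3} is the mean of
\[
 (1-|m|^2)^{-1}+(1-|n|^2)^{-1}-2\Re\,(1-mn)^{-1},
\]
and it remains to expand the three geometric series.
\end{proof}

\begin{prop}\label{boundary}
The limit $\ell(E)=\lim_{\eta\downarrow0}\ell(E+i\eta)$ exists for every real $E$. It is even in
$E$, and $0\leq\ell(E)\leq\av{|S|}$. One has
\[
 \ell(z)=\eta+P[\ell](z),\qquad \int_\R\ell(E)\,\d E=\frac\pi2\av{S^2},\qquad |\av S|\leq\ell(0).
\]
\end{prop}
\begin{proof}
The limit exists by the monotonicity in~\eqref{id2}, and $\ell(-\bar z)=\ell(z)$. The harmonic
function $\ell-\eta=\Re\av{Sm}$ takes values in $[0,\av{|S|}]$ by~\eqref{id1}. It is therefore the
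Poisson integral of its boundary values.

Let $z=i\eta$, so that $m$ is real. By~\eqref{duhamel}, $2\eta m$ is the convolution of $S-Sm^2$
with an approximate identity. First, this gives $\av{m^2}\leq\av{S^2}/(4\eta^2)$, and so
$\av{S^2m^4}\to0$ as $\eta\to\infty$ by dominated convergence. It follows that
$\av{|2\eta m-S|^2}\to0$. Hence
\[
 \frac2\pi\int\ell\,\d E=\lim_{\eta\to\infty}2\eta P[\ell](i\eta)
 =\lim_{\eta\to\infty}\av{2\eta mS}=\av{S^2}.
\]
Lastly, $(\artanh m)'=S-2\eta m/(1-m^2)$. Lemma~\ref{zero} and~\eqref{id1} now give
$|\av S|\leq\ell(i\eta)$ for all $\eta>0$.
\end{proof}

Since~\eqref{Omega} is even in $\mu$, we may split each weight equally between $\pm\mu_j$. We thus
assume that $\mu_1,\dots,\mu_N$ are distinct and that the probability measure
$\sum\nu_j\delta_{\mu_j}$ is even. Then $N$ is $2r$ or $2r+1$, and $N\leq2$ in
Theorems~\ref{thmA} and~\ref{thmB}. With $\psi$ the digamma function, set
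\[
 q(z)=\begin{cases}
 \gamma+\log4\pi T+\sum_j\nu_j\,\psi\big(\frac12-\frac{i(z-\mu_j)}{2\pi T}\big),&T>0,\\[1mm]
 \gamma+\sum_j\nu_j\log\big(-2i(z-\mu_j)\big),&T=0.
 \end{cases}
\]
This function is holomorphic on $\C_+$. Its boundary values are $Q-i\tau$, where $Q$ is real and
even, $Q(E)=\log|E|+O(1)$ at infinity, and
\begin{equation}\label{tau}
 \tau(E)=\frac\pi2\sum_j\nu_j\tanh\frac{E-\mu_j}{2T}.
\end{equation}
For $T=0$ the hyperbolic tangent becomes $\sgn(E-\mu_j)$. The growth and the boundary
singularities of $\Re q$ are at most logarithmic, so $\Re q=P[Q]$.

\begin{theorem}\label{linear}
For every admissible $S$ the limit~\eqref{Omega} exists in $(-\infty,+\infty]$, and
\begin{equation}\label{lin}
 \pi^2\,\Omega(S)=\int_\R Q(E)\,\ell(E)\,\d E-\pi\gamma\av S.
\end{equation}
\end{theorem}
\begin{proof}
It suffices to treat the term belonging to one value $\mu$. By Proposition~\ref{boundary}, the
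expression in braces in~\eqref{Omega} has the form~\eqref{lin} with the kernel
\[
 Q_\Lambda(E)=\gamma+\log2\Lambda-2\pi T\sum_{0<\omega_k<\Lambda}
 \frac{\omega_k}{(E-\mu)^2+\omega_k^2}.
\]
Let the sum have $J$ terms and put $t=(E-\mu)/(2\pi T)$. Apart from the constant
$\log(\Lambda/2\pi T)-\psi(J+\frac12)$, which tends to zero, $Q_\Lambda$ equals
\[
 \gamma+\log4\pi T+\psi(\tfrac12)
 +\sum_{k=0}^{J-1}\Big(\frac1{k+\frac12}-\Re\frac1{k+\frac12+it}\Big).
\]
This increases to $\gamma+\log4\pi T+\Re\psi(\frac12+it)$. For $T=0$ the kernel is
$\gamma+\log2|E-\mu|-\frac12\log(1+(E-\mu)^2/\Lambda^2)$, which also increases with $\Lambda$. As
$\ell$ is non-negative, bounded and integrable, monotone convergence applies.
\end{proof}

\begin{remark}
For periodic $S$ the density of states is $\pi^{-1}\partial_\eta\ell(E+i0)$. Moving this derivative
onto the one-particle free energy turns the usual renormalized integral over the
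bands~\cite[Eq.~(42)]{T06} into~\eqref{lin}, up to a term independent of $S$.
\end{remark}

\begin{expl}\label{const}
If $S\equiv M>0$, then $\ell(E)=(M^2-E^2)_+^{1/2}$. For $T=0$ and $0\leq\mu\leq M$ we obtain
\[
 \Omega(M)=\frac{M^2}{2\pi}\Big(\log M-\frac12\Big)+\frac{\gamma}{2\pi}(M^2-2M)+\frac{\mu^2}{2\pi},
\]
in agreement with~\cite[Eq.~(4)]{T06}. The only positive critical point of this expression is
$M=1$.
\end{expl}

\section{Some properties of finite-gap potentials}\label{s2}
\noindent Let $\Gamma=-\Gamma$ be a union of $g\geq0$ bounded intervals $(e_j^-,e_j^+)$ with
disjoint closures, called gaps, and let $\Sigma=\R\setminus\Gamma$. Put
\[
 s(z)=\prod_{j=1}^g\sqrt{(z-e_j^-)(z-e_j^+)},\qquad s(z)\sim z^g\ \text{ at infinity in }\C_+.
\]
This function is real on $\Sigma$ and imaginary on $\Gamma$. Let $\TT$ be the set of triples
$(A,B,C)$ of real polynomials in $z$ such that
\begin{itemize}
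\item $A$ is monic of degree $g$, and $B$ and $C$ have degree less than $g$;
\item $A$ and $C$ have the parity of $g$, and $B$ has the opposite parity;
\item $A^2-B^2-C^2=s^2$, and $A/s\geq1$ in the interior of $\Sigma$.
\end{itemize}
We close the system~\eqref{fsystem} by a feedback law:
\begin{equation}\label{flow}
 A'=2SC,\quad B'=2zC,\quad C'=2SA-2zB,\qquad S=\text{coefficient of $z^{g-1}$ in }B.
\end{equation}
An admissible potential is called a \emph{$\Gamma$-potential} if it is almost surely generated by
an orbit of~\eqref{flow} in $\TT$. If $0\in\Gamma$, then $g$ is odd and $A(0)=C(0)=0$. In this case
\[
 \varepsilon=iB(0)/s(0)
\]
equals $\pm1$ and is constant along orbits.

\begin{prop}\label{direct}
$\Gamma$-potentials exist, and they all have the same function $w$. It is continuous on
$\overline{\C_+}$ and satisfies $\d w/\d z=-iA_0/s$ for a real polynomial $A_0$. Moreover, $\ell=0$
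on $\Sigma$ and $\ell>0$ on $\Gamma$. If $0\in\Gamma$, then $\av S=\ell(0)$ holds exactly when
$\varepsilon=1$ almost surely, and such $\Gamma$-potentials exist.
\end{prop}
\begin{proof}
The set $\TT$ contains the triple defined by $A\pm B=\prod(z-e_j^\mp)$ and $C=0$. For any triple in
$\TT$, the polynomial $A$ has a zero in each closed gap, because $s$ changes sign across the gap.
Thus $A$ has bounded coefficients. So do $B$ and $C$, since $B^2+C^2=A^2-s^2$. Hence $\TT$ is
compact.

The flow~\eqref{flow} preserves degrees, parities and $A^2-B^2-C^2$. In the interior of $\Sigma$ it
therefore keeps $|A/s|\geq1$, and by continuity it keeps the sign of $A/s$. So $\TT$ is invariant.
Any invariant probability measure, provided by the Krylov--Bogolyubov theorem, defines a
$\Gamma$-potential. The symmetry $(A,B,C)\mapsto(A,-B,-C)$ reverses $S$ and $\varepsilon$. If
$0\in\Gamma$, the measure may thus be taken on the non-empty compact invariant set
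$\{\varepsilon=1\}$.

We claim that along every orbit
\begin{equation}\label{mn}
 m=\frac{C+iB}{A+s},\qquad n=\frac{C-iB}{A+s}.
\end{equation}
The factor of $A/s$ belonging to a gap has an argument bounded by half the angle under which that
gap is seen from $z$. So $\Re(A/s)>0$ and $A+s\neq0$ on $\C_+$. On $\R$, the function $A+s$ could
vanish only at an endpoint of a gap where $A=0$. There $B$ and $C$ would vanish too, and $s^2$
would have a double zero, which it does not. The right-hand sides of~\eqref{mn} are therefore
continuous on $\overline{\C_+}$ and vanish at infinity. Their squared modulus is $1$ on $\Gamma$ and
$(A-s)/(A+s)<1$ in the interior of $\Sigma$, so they map $\C_+$ into the unit disc. Substitution
of~\eqref{flow} shows that they solve~\eqref{riccati}. This proves~\eqref{mn}, and with it
$(f_0,f_1,f_2)=(A,B,C)/s$.

Now~\eqref{id2} gives $\d w/\d z=-iA_0/s$ with $A_0=\av A$, so $w$ is continuous up to $\R$. Near an
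interior point of $\Sigma$, $|m|$ stays away from $1$ uniformly on $\TT$. By~\eqref{id1},
$\ell=0$ on $\Sigma$. Consequently the integral of $A_0/|s|$ over each gap is zero. These
conditions determine the monic polynomial $A_0$, since the difference of two candidates has
degree less than $g$ and a zero in each gap. They then determine $w$, as $w(i\eta)-\eta\to0$ for
$\eta\to\infty$. In each gap $\ell\geq0$ has only one critical point, so $\ell>0$ there.

If $0\in\Gamma$, then $m(x,0)=\varepsilon$ by~\eqref{mn}, so $\ell(0)=\av{\varepsilon S}$.
Conditioning on the value of $\varepsilon$ produces $\Gamma$-potentials with the same $\ell$. Hence
$\av S=\ell(0)\,\EE\varepsilon$.
\end{proof}

\noindent Since $if_0$ is the trace of the Green matrix on the diagonal, the formula $f_0=A/s$
shows that $H_S$ has spectrum $\Sigma$. The orbits of~\eqref{flow} give the usual real finite-gap
potentials~\cite{GH}. We shall need the following converse.

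\begin{prop}\label{converse}
Let $u\geq0$ be lower semicontinuous on $\R$, and positive at all but finitely many points of
$\Gamma$. If $S$ is admissible, $\ell=0$ almost everywhere on $\Sigma$, and
\[
 \lim_{\eta\downarrow0}\int u(E)\,\partial_\eta\ell(E+i\eta)\,\d E=0,
\]
then $S$ is a $\Gamma$-potential.
\end{prop}
\begin{proof}
Fix $x$. By stationarity, the means in~\eqref{id1}--\eqref{id3} are expectations at this $x$. By
reflection, $\ell$ extends across the interior of $\Sigma$ to a harmonic function odd in $\eta$.
Locally uniformly on that set, $\ell/\eta$ thus stays bounded and
$\ell/\eta-\partial_\eta\ell\to0$ as $\eta\downarrow0$. Apply Fatou's lemma to~\eqref{id1}
and~\eqref{id3}. Almost surely, the boundary values satisfy $n=\bar m$ and $|m|<1$ almost
everywhere on $\Sigma$. Let $h$ be one of the functions $f_0\pm f_1$, $f_0\pm f_2$.
By~\eqref{recip}, $h$ is positive almost everywhere on $\Sigma$.

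Let $\lambda$ be the vague limit of $\Re f_0(x,E+i\eta)\,\d E$. Fatou's lemma and~\eqref{id2} give
$\EE\int u\,\d\lambda=0$. For each fixed $E$ they also give
\[
 \EE\lambda(\{E\})\leq\pi\liminf_{\eta\downarrow0}\eta\,\partial_\eta\ell(E+i\eta)=0,
\]
because $\partial_\eta\ell$ is integrable in $\eta$ near $0$. So $\lambda(\Gamma)=0$ almost surely.

As $0<\Re h<2\Re f_0$, the Pick function $ih$ is real and strictly increasing on each gap. Hence
there is $t_j\in[e_j^-,e_j^+]$ such that $\arg h=\pi/2$ on $(e_j^-,t_j)$ and $\arg h=-\pi/2$ on
$(t_j,e_j^+)$. The bounded harmonic functions $\arg h$ and $\arg\big(\prod(z-t_j)/s\big)$ now have
the same boundary values almost everywhere. Since $h(i\eta)\to1$, we get $sh=\prod(z-t_j)$.

It follows that $(A,B,C)=s\,(f_0,f_1,f_2)$ belongs to $\TT$; the parities come from the symmetry
$z\mapsto-\bar z$. This holds almost surely for all rational $x$, and then for all $x$ by
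continuity and the compactness of $\TT$. The differential equations in~\eqref{flow} are those
in~\eqref{fsystem}. The coefficient of $z^g$ in the third one gives the feedback law.
\end{proof}

\begin{lemma}\label{three}
Let $g\leq3$, and let $S$ be generated by an orbit in $\TT$, with $\varepsilon=1$ if
$0\in\Gamma$. If $g=0$, then $S\equiv0$. If $\Gamma=(-M,M)$, then $S\equiv M$. If
$\Gamma=(-c,-b)\cup(-a,a)\cup(b,c)$ with $0\leq a<b<c$, then $S$ is a translate
of~\eqref{crystal}.
\end{lemma}
\begin{proof}
For $g=0$ the triple is $(1,0,0)$, and for $g=1$ it is $(z,M,0)$. For $g=3$ we have $s(0)=-iabc$, so
\[
 A=z^3+\alpha z,\qquad B=Sz^2-abc,\qquad C=\tfrac12S'z.
\]
For $g=2$ the triple takes this form, with $a=0$, after multiplication by $z$. Comparing
coefficients in $A^2-B^2-C^2=(z^2-a^2)(z^2-b^2)(z^2-c^2)$ gives $2\alpha=S^2-a^2-b^2-c^2$ and
\[
 S'^2=\Pi(S):=(S+a+b+c)(S-a-b+c)(S-a+b-c)(S+a-b-c).
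\]
The third equation in~\eqref{flow} reads $S''=\frac12\Pi'(S)$. The roots of $\Pi$ are simple, and
appear above in increasing order. The only bounded solution, up to translation, is thus the
oscillation between $a+b-c$ and $a-b+c$.

The function~\eqref{crystal} is elliptic of order two, with simple poles of residues $\pm1$ in the
variable $x$. The square of its derivative is therefore a monic quartic in $S_*$ that vanishes at
its critical values. These are taken at $\xi=-\beta/2$ modulo half-periods. From
$\sn^2(\beta/2)=(c-a)/(c+b)$ and $\cd^2(\beta/2)=(c+a)/(c+b)$ one finds that they are the four roots
of $\Pi$. So~\eqref{crystal} is this oscillation.
\end{proof}

\section{Minimization of the grand potential over admissible potentials}\label{s3}
\noindent According to Section~\ref{s1}, we have to minimize the linear expression~\eqref{lin}, and
every admissible potential obeys the linear constraints $\ell\geq0$, $\partial_\eta\ell\geq0$ and
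$\av S\leq\ell(0)$. We now construct multipliers $\rho$ and $u$ for the first two.

Poisson integrals are extended to $\C$ as even functions of $\eta$. If $|D|$ denotes the Fourier
multiplier $|\xi|$ on $\R$, then $-\partial_\eta P[v]=P[|D|v]$ on $\C_+$, and $-\Delta P[v]$ is the
distribution $2|D|v$ carried by the real axis. Put
\[
 \sigma=\gamma\delta_0+\pi^{-1}(1-Q)_+\,\d E.
\]
This is a finite measure with compact support. We write $\|\sigma\|$ for its mass.

\begin{prop}\label{obstacle}
There is an even function $u:\R\to[0,\infty]$ with compact support such that
$u+\gamma\log|E|$ extends continuously to $\R$ and
\begin{equation}\label{rho}
 \rho:=|D|u+Q-\pi\gamma\delta_0
\end{equation}
is a positive measure without atoms, carried by $\{u=0\}$. One has $u>0$ wherever $Q<0$. The
support of $u$ lies within distance $C_0(1+\|\sigma\|)$ of that of $\sigma$, where $C_0$ is an
absolute constant.
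\end{prop}
\begin{proof}
We use Perron's method. Let $W(z)=\Im\int_0^zq$ on $\overline{\C_+}$, extended evenly in $\eta$. It
is continuous, and $\Delta W$ is the measure $2Q\,\d E$ on $\R$. Let $\mathcal V$ be the family of
superharmonic functions $V$ on $\C$ for which
\[
 U:=V+W-\gamma\log|z|\geq0.
\]

We first exhibit a member of $\mathcal V$. Let $\varphi\geq0$ be $\log(1/|E|)$ times a smooth cutoff
supported in $(-1,1)$ and equal to $1$ near $0$. It differs by an $H^2$ function from
$\frac12\log(1+E^{-2})$, whose image under $|D|$ is $\pi\delta_0-(1+E^2)^{-1}$. Hence
$|D|\varphi\geq\pi\delta_0-C_0$ for some $C_0>0$. With $R=C_0(1+\|\sigma\|)$, the function
$\bar u=\varphi(\cdot/R)*\sigma$ satisfies
\[
 |D|\bar u\geq\pi\sigma-1\geq\pi\gamma\delta_0-Q.
\]
So the continuous function $P[\bar u]-W+\gamma\log|z|$ belongs to $\mathcal V$.

By the minimum principle, $\mathcal V$ is locally uniformly bounded below. The lower regularization
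$V$ of its infimum is then superharmonic~\cite[Section 3.4]{Ran}. The obstacle $\gamma\log|z|-W$ is
continuous with values in $[-\infty,\infty)$, so $V$ belongs to $\mathcal V$ and is its least
element. Like $\mathcal V$, it is invariant under reflection in both axes. Let $U$ correspond to
this $V$, and let $u=U|_\R$.

Replacing $V$ on a disc by the harmonic function with the same boundary values does not leave
$\mathcal V$ in two cases. The first is a closed disc disjoint from $\R$, where the obstacle is
harmonic. The second is a small disc around a point where $U>0$, on which a constant separates $V$
from the obstacle. By minimality, $-\Delta V$ is carried by the closed subset $\{u=0\}$ of $\R$. On
this set $V$ coincides with the obstacle, so its restriction is finite and continuous. By the
continuity principle~\cite[Theorem 3.1.3]{Ran}, $V$ is finite and continuous on $\C$. In particular
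$-\Delta V$ has no atoms.

The bounds $0\leq U\leq P[\bar u]$ give the statement about the support. They also show that the
continuous function $U-P[\bar u]$ vanishes at infinity, whence $U=P[u]$ and $-\Delta V=2\rho$.
Finally, near a point where $Q<0$ the function $U\geq0$ is superharmonic and not harmonic, so it
cannot vanish there.
\end{proof}

Let $F(z)=\pi^{-1}\int u(t)(t-z)^{-1}\,\d t$, so that $\Im F=U$ on $\C_+$, and define
\[
 \Phi=i\Big(q-\frac{\d F}{\d z}\Big).
\]
For large $|E|$ the measure $\rho$ has density $Q+O(E^{-2})$. In particular $\rho\neq0$. Taking
Poisson integrals in~\eqref{rho}, we find
\begin{equation}\label{pick}
 \Im\Phi=\Re q-\partial_\eta U=P[\rho+\pi\gamma\delta_0]>0,\qquad
 \Re\Phi=\partial_EU-\Im q.
\end{equation}
So $\Phi$ is a Pick function. On the open set $\{0<u<\infty\}$ it is real analytic with $\Phi'>0$,
and
\begin{equation}\label{uprime}
 u'=\Phi-\tau.
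\end{equation}
In~\eqref{uprime} and in the next proof, primes refer to the spectral variable.

\begin{prop}\label{count}
The set $\{u>0\}$ has at most $N$ components on which $u$ is finite.
\end{prop}
\begin{proof}
Such a component is a bounded interval at whose ends $u$ vanishes. For $T=0$ it must contain one
of the $\mu_j$. Otherwise $\tau$ would be constant on it, and $u$ would be convex
by~\eqref{uprime}.

Let $T>0$ and suppose that there are $N+1$ such components. Choose a maximum point $E_k$ of $u$ in
each. By~\eqref{uprime},
\begin{equation}\label{contact}
 \Phi(E_k)=\tau(E_k),\qquad \Phi'(E_k)\leq\tau'(E_k).
\end{equation}
We change to the variable $X=e^{z/T}$, and put $X_k=e^{E_k/T}$ and $Y_j=e^{\mu_j/T}$. The functions
$\Phi$ and $\tau$ become
\[
 \widetilde\Phi(X)=\Phi(T\log X),\qquad
 \widetilde\tau(X)=\frac\pi2\sum_{j=1}^N\nu_j\frac{X-Y_j}{X+Y_j}.
\]
For a function $f$, let $\mathcal L(f)$ be the Loewner matrix of order $N+1$. Its entries are
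$(f(X_k)-f(X_l))/(X_k-X_l)$ for $k\neq l$ and $f'(X_k)$ for $k=l$. We have
\[
 \mathcal L(\widetilde\tau)_{kl}=\pi\sum_{j=1}^N\frac{\nu_jY_j}{(X_k+Y_j)(X_l+Y_j)},
\]
so $\mathcal L(\widetilde\tau)$ has rank at most $N$.

On the other hand, $\widetilde\Phi$ is a Pick function which is real and analytic near each $X_k$.
Its Nevanlinna representation gives
\[
 \mathcal L(\widetilde\Phi)_{kl}=\alpha+\int\frac{\d\lambda(t)}{(t-X_k)(t-X_l)},
\]
with $\alpha\geq0$ and a positive measure $\lambda$. On the negative half-line, $\lambda$ has the
positive density $\pi^{-1}\Im\Phi(T\log|t|+i\pi T)$. The functions $(t-X_k)^{-1}$ are linearly
independent there, so $\mathcal L(\widetilde\Phi)$ is positive definite.

By~\eqref{contact}, $\mathcal L(\widetilde\tau)-\mathcal L(\widetilde\Phi)$ is diagonal with
non-negative entries. Hence $\mathcal L(\widetilde\tau)$ is positive definite, which contradicts
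the bound on its rank.
\end{proof}

From now on $\Gamma$ is the interior of the support of $u$, and $\Sigma=\R\setminus\Gamma$. The
components of $\{u>0\}$ that miss the origin come in pairs, and there are at most $N\leq2r+1$ of
them. Thus $\Gamma$ is a set of the kind considered in Section~\ref{s2}, and
\begin{equation}\label{g}
 g\leq2r+1;\qquad g\leq N\ \text{ if }\gamma=0;\qquad 0\in\Gamma\ \text{ if }\gamma>0.
\end{equation}
The function $u$ vanishes on $\Sigma$ and at no more than finitely many points of $\Gamma$. Having
no atoms, $\rho$ is carried by $\Sigma$.

\begin{lemma}\label{density}
In the interior of $\Sigma$, the measure $\rho$ has an almost everywhere positive density.
\end{lemma}
\begin{proof}
Both $F$ and $q$ continue analytically across this set, since for $T=0$ the points $\mu_j$ lie in
$\Gamma$. By~\eqref{pick}, $\rho$ has the real analytic density $\Im\Phi\geq0$ there, and
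$\Re\Phi=\tau$. If the density vanished on an interval, then $\Phi=\tau$ on that interval. For
$T=0$ this would make $\Phi$ a real constant. For $T>0$ it would give $\Phi$ a pole at
$\mu_1+i\pi T$. Neither is possible.
\end{proof}

\begin{theorem}\label{main}
The minimum in~\eqref{prob} is attained and equals $-\pi^{-2}\int u\,\d E$. For $\gamma=0$ the
minimizers are exactly the $\Gamma$-potentials. For $\gamma>0$ they are exactly the
$\Gamma$-potentials with $\varepsilon=1$ almost surely.
\end{theorem}
\begin{proof}
Let $\Omega(S)<\infty$, so that $\int\ell(E)\log(2+|E|)\,\d E<\infty$. We evaluate the first
identity in~\eqref{pick} at $E+i\eta$ and integrate it against $\ell(E)\,\d E$. The Poisson kernel
and its $\eta$-derivative are symmetric, and $P[\ell]=\ell-\eta$. Fubini's theorem gives
\begin{multline*}
 \int\ell(E)\Re q(E+i\eta)\,\d E-\int u(E)\big(\partial_\eta\ell(E+i\eta)-1\big)\,\d E\\
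 =\int P[\ell](E+i\eta)\,\d\rho(E)+\pi\gamma\big(\ell(i\eta)-\eta\big).
\end{multline*}
As $\eta\downarrow0$ the first integral tends to $\int Q\ell\,\d E$, by dominated convergence.
Theorem~\ref{linear} therefore yields
\begin{multline}\label{duality}
 \pi^2\Omega(S)+\int u\,\d E=\pi\gamma\big(\ell(0)-\av S\big)\\
 +\lim_{\eta\downarrow0}\Big\{\int u(E)\,\partial_\eta\ell(E+i\eta)\,\d E
 +\int P[\ell](E+i\eta)\,\d\rho(E)\Big\}.
\end{multline}
The three terms on the right are non-negative by Propositions~\ref{identities}
and~\ref{boundary}. This proves the lower bound.

Let $S$ be a $\Gamma$-potential, with $\varepsilon=1$ if $\gamma>0$. By Proposition~\ref{direct},
such potentials exist, $\Omega(S)$ is finite, and the first term vanishes. For $E\in\Gamma$ and
$\eta\leq1$, the function $\partial_\eta\ell=\Re(A_0/s)$ is bounded by a multiple of $1/|s(E)|$ and
tends to zero with $\eta$. Since $u/|s|$ is integrable, the second term tends to zero. Likewise
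$P[\ell](E+i\eta)$ is bounded by a multiple of $(1+E^2)^{-1}$ and tends to zero on $\Sigma$, so the
third term tends to zero. Hence the bound is attained.

Conversely, for a minimizer all three terms vanish in the limit. By Fatou's lemma
$\int\ell\,\d\rho=0$, and by Lemma~\ref{density} $\ell=0$ almost everywhere on $\Sigma$.
Proposition~\ref{converse} shows that $S$ is a $\Gamma$-potential. If $\gamma>0$, then also
$\av S=\ell(0)$, which means that $\varepsilon=1$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Here $r\leq1$ and $N\leq2$. By~\eqref{g}, $g$ is $1$ or $3$ if $\gamma>0$, and $g\leq2$ if
$\gamma=0$. The result follows from Theorem~\ref{main} and Lemma~\ref{three}, since changing the
sign of $\varepsilon$ changes that of $S$.
\end{proof}

\begin{remark}
For $T>0$, the value $\Omega(S_*)$ is also the limit of the minimal grand potentials on long
circles. If $S$ has period $L$, the monodromy matrix $Y$ of~\eqref{system} has eigenvalues
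$e^{\pm Lw}$. On a circle of length $L$ with periodic or antiperiodic boundary conditions, $\ell$ is
replaced in~\eqref{Omega} by
\[
 L^{-1}\log|\operatorname{tr}Y\mp2|=\ell+2L^{-1}\log|1\mp e^{-Lw}|.
\]
As $\Re w\geq\eta$, the total correction is exponentially small in $L$, uniformly in
$S\in L^2(0,L)$. This gives the lower bound. For the upper bound one takes $tS_*(tx)$, with $t\to1$
chosen so that $L$ is a period.
\end{remark}

\section{Dependence of the minimizers on the parameters}\label{s4}
\noindent We keep the weights $\nu_j$ fixed and write $\mathbf p=(\gamma,T,\mu_1,\dots,\mu_N)$. By
Theorem~\ref{main} and Proposition~\ref{direct}, all minimizers of $\Omega_{\mathbf p}$ have the same
functions $w_{\mathbf p}$ and $\ell_{\mathbf p}$, and $\Gamma=\{E:\ell_{\mathbf p}(E)>0\}$.

\begin{prop}\label{continuity}
For each $z\in\C_+$, $w_{\mathbf p}(z)$ is continuous in $\mathbf p$. The boundary functions
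$\ell_{\mathbf p}$ are weak-$*$ continuous in $L^\infty(\R)$, with locally uniformly bounded
supports. For minimizers, $\av{S^2}$ is continuous in $\mathbf p$, and so is $\av S$ on $\gamma>0$.
\end{prop}
\begin{proof}
Let $\mathbf p_k\to\mathbf p$, and let $S_k$ be corresponding minimizers. The function
$\Re\psi(\frac12+it)-\log|t|$ is integrable and bounded below on $\R$. Hence, even if $T_k\to0$, the
kernels $Q_k$ converge to $Q$ in $L^1_{\rm loc}$ and exceed $1$ outside a fixed interval. By
Proposition~\ref{obstacle} the sets $\Gamma_k$ are uniformly bounded. So are the coefficients of the
associated triples, and therefore so are $S_k$ and $S_k'$.

Along a subsequence, the laws of $S_k$ on $C(\R)$ converge to the law of an admissible $S$. The
value $m(0,z)$ depends continuously on the potential, because a limit of solutions
of~\eqref{riccati} in the unit disc is the unique such solution. Thus $w_{\mathbf p_k}(z)$,
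$\av{S_k}$ and $\av{S_k^2}$ converge to the corresponding quantities for $S$. The boundary functions
$\ell_{\mathbf p_k}$ are uniformly bounded and their Poisson integrals converge, so they converge
weak-$*$. If $\widetilde S$ is any minimizer for $\mathbf p$, then~\eqref{lin} gives
\[
 \Omega_{\mathbf p}(S)=\lim\Omega_{\mathbf p_k}(S_k)\leq\lim\Omega_{\mathbf p_k}(\widetilde S)
 =\Omega_{\mathbf p}(\widetilde S).
\]
So $S$ is a minimizer. The quantities in the statement are the same for all minimizers, and hence
converge along the whole sequence.
\end{proof}

We next locate the homogeneous phases. For $M>0$ and $E,t\in(-M,M)$ put
\begin{gather*}
 G_M(E,t)=\log\frac{M^2-Et+\sqrt{(M^2-E^2)(M^2-t^2)}}{M|E-t|},\\
 u_M(E)=\gamma\,G_M(E,0)-\frac1\pi\int_{-M}^MG_M(E,t)\,Q(t)\,\d t.
\end{gather*}

\begin{prop}\label{criterion}
The constant $M>0$ solves~\eqref{prob} if and only if
\begin{equation}\label{two}
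 u_M\geq0\ \text{ on }(-M,M),\qquad
 Q(E)\geq\frac1\pi\int_{-M}^M\frac{u_M(t)}{(E-t)^2}\,\d t\ \text{ for }|E|>M.
\end{equation}
The zero potential solves~\eqref{prob} if and only if $\gamma=0$ and $Q\geq0$.
\end{prop}
\begin{proof}
The kernel $G_M$ is the Green function of the plane slit along $\{E\in\R:|E|\geq M\}$. Extend $u_M$
by zero. By the maximum principle, it is the only function vanishing for $|E|\geq M$ such that
$u_M+\gamma\log|E|$ is continuous and $|D|u_M=\pi\gamma\delta_0-Q$ on $(-M,M)$. For $|E|>M$, the
integral term in~\eqref{two} is $-|D|u_M(E)$.

If $M$ is a minimizer, then $\Gamma=(-M,M)$ and $u=u_M$. In that case~\eqref{two} states that
$u\geq0$ and $\rho\geq0$. Conversely, assume~\eqref{two}. The continuous function
$P[u_M]-W+\gamma\log|z|$ is superharmonic off $\pm M$, and hence everywhere. So~\eqref{rho}, with
$u_M$ in place of $u$, defines a positive measure carried by $|E|\geq M$. The derivation
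of~\eqref{duality} applies to this pair. Its right-hand side is non-negative, and it vanishes for
$S\equiv M$.

Finally, $S\equiv0$ is a minimizer exactly when $u=0$. This happens exactly when the obstacle
itself belongs to $\mathcal V$, that is, when $\gamma=0$ and $Q\geq0$.
\end{proof}

\noindent The inequalities~\eqref{two} may be compared with the two stability tests, against a
single baryon and against small periodic waves, by which the phase boundaries are computed
in~\cite{T24}.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $S_{\mathbf p}$ be a minimizer and $\Omega_*(\mathbf p)$ the minimum. Then
\[
 \Omega_{\mathbf p'}(S_{\mathbf p'})-\Omega_{\mathbf p}(S_{\mathbf p'})
 \leq\Omega_*(\mathbf p')-\Omega_*(\mathbf p)
 \leq\Omega_{\mathbf p'}(S_{\mathbf p})-\Omega_{\mathbf p}(S_{\mathbf p}).
\]
For $T>0$ the kernel $Q$ is smooth in $E$ and $\mathbf p$. By~\eqref{lin} and
Proposition~\ref{continuity}, the partial derivatives of
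$\mathbf p\mapsto\Omega_{\mathbf p}(S_{\mathbf p'})$ in $\mu$ and $T$ are jointly continuous in
$(\mathbf p,\mathbf p')$. The same holds for the derivative in $\gamma$ where $\gamma>0$. This proves
the $C^1$ statements. The continuity of $\av{S_*^2}$ is part of Proposition~\ref{continuity}.

Now let $T=0$. Since $Q(\mu)=-\infty$, we have $\mu\in\Gamma$. If $S_*\equiv M$, it follows that
$M>\mu$, and Example~\ref{const} forces $M=1$. So it remains to test~\eqref{two} for $M=1$ and
$\mu<1$. Let
\[
 v(E)=\int_{|E|}^1\Big(\arccos t+\gamma\,\frac{\sqrt{1-t^2}}{t}\Big)\d t\quad\text{for }|E|\leq1,
\]
and $v=0$ elsewhere. The function
\[
 \arcsin z-\gamma\,\frac{\sqrt{1-z^2}}{z}-i\big(\gamma+\log(-2iz)\big)
\]
is holomorphic on $\C_+$ and vanishes at infinity. The real part of its boundary distribution is
$\d v/\d E$, so the imaginary part is $|D|v$. This means that
\[
 |D|v+\gamma+\log2|E|-\pi\gamma\delta_0
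 =\Big(\arcosh|E|+\gamma\,\frac{\sqrt{E^2-1}}{|E|}\Big)\mathbf 1_{|E|>1}\geq0.
\]
In addition,
\[
 \frac\pi2\,|D|(\mu-|E|)_+=\frac12\log\frac{|E^2-\mu^2|}{E^2}=Q-\gamma-\log2|E|.
\]
Hence $u_1=v-\frac\pi2(\mu-|E|)_+$, and the second inequality in~\eqref{two} always holds. The first
holds exactly when $\mu\leq\min_{0\leq E\leq1}\big(E+\frac2\pi v(E)\big)$. With $E=\cos\theta$, this
convex function of $E$ has derivative $1-\frac2\pi(\theta+\gamma\tan\theta)$, and
\[
 v=\sin\theta-\theta\cos\theta+\gamma\big(\artanh(\sin\theta)-\sin\theta\big).
\]
The minimum is therefore $\mu_c$. It is less than the value $1$ taken at $E=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The first part follows from Theorem~\ref{main}, \eqref{g} and Lemma~\ref{three}. For the second, let
$T=0$ and $\gamma>0$, and fix the weights. Take as positive chemical potentials $\mu_j=jR$ for $j<r$
and $\mu_r=tR$, where $t\in[r,r+1]$ and $R$ is large. If $\mu_i$ is the point of the symmetrized
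list nearest to $E$, then
\[
 Q(E)\geq\nu_i\log|E-\mu_i|+(1-\nu_i)\log(R/2),\qquad \nu_i<1.
\]
For large $R$ this gives $(1-Q)_+\leq\log_+(1/|E-\mu_i|)$. By Proposition~\ref{obstacle}, $\Gamma$
lies within a distance of $\{0,\pm\mu_1,\dots,\pm\mu_r\}$ which is bounded independently of $R$ and
$t$. It also contains these $2r+1$ points. So $g=2r+1$ for large $R$.

The total length $|\Gamma|$ is bounded as well. Proposition~\ref{boundary} gives
$\av{|S|}^2\leq\av{S^2}\leq\frac2\pi|\Gamma|\av{|S|}$ for a minimizer. Hence
$|w+iz|\leq\av{|S|}$ is bounded independently of $R$ and $t$. The numbers $k_j=-\Im w(\mu_j)$ thus
satisfy $k_j=\mu_j+O(1)$.

For fixed $R$ they are continuous in $t$. Indeed, $\Im w$ is constant on each gap and
$\{Q<0\}\subset\Gamma$. By reflection, $w$ extends holomorphically to a disc around $\mu_j$, with
radius and bound uniform in $t$. Proposition~\ref{continuity} and Vitali's theorem then give the
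continuity. If $r\geq2$, the quotient $k_r/k_1=t+O(1/R)$ is therefore continuous and not constant.
We choose $t$ so that it is irrational.

Suppose that a potential of period $L$ were a minimizer. For real $E$ its monodromy matrix has real
trace $2\cosh Lw(E)$. Since $\Re w(\mu_j)>0$, this requires $Lk_j\in\pi\mathbb Z$ for all $j$. Then
$k_r/k_1$ would be rational, a contradiction.
\end{proof}

\end{document}
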